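\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[]{Singularity formation for the binormal flow\\ of smooth tori in $\mathbb R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the binormal flow of surfaces in $\R^4$, also known as the skew mean curvature flow. We first observe that for surfaces invariant under a Hopf action it reduces to a 1-D Schr\"odinger map on $\mathbb S^2$ with a variable coupling. Then we construct smooth embedded tori that become singular in finite time. A neck shaped like a complex conic shrinks to a point, at a rate that we determine, and the torus turns into an immersed sphere with a double point. Since smooth closed curves in $\R^3$ remain smooth, two is the lowest dimension in which the binormal flow breaks down from smooth compact data.
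\end{abstract}

\section{Introduction}

\subsection{Regularity issues for the binormal flow}
The binormal flow of a curve in $\R^3$ parametrized by arclength is
\begin{equation}\label{BF}
\chi_t=\chi_x\wedge\chi_{xx}.
\end{equation}
The tangent vector $T=\chi_x$ solves the Schr\"odinger map equation on $\mathbb S^2$, and Hasimoto's transformation \cite{Ha} leads to the 1-D cubic Schr\"odinger equation. Solutions that form a corner in finite time were described by Guti\'errez, Rivas and Vega \cite{GRV}. Banica and Vega studied their perturbations, their continuation past the singular time and the transfer of energy and momentum that they produce \cite{BV1,BV2}; see \cite{BV3} for a survey of later results. These solutions are infinite curves whose curvature is not square integrable. This is unavoidable: $\int|T_x|^2dx$ is conserved, and a smooth closed curve stays smooth forever.

To look for singularities arising from smooth compact data one has to raise the dimension. An oriented $n$-dimensional submanifold of $\R^{n+2}$ moves by the binormal flow if
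\begin{equation}\label{SMCF}
\partial_tF=JH,
\end{equation}
where $H$ is the mean curvature vector and $J$ is the rotation by $\pi/2$ in the normal plane. Smooth closed submanifolds generate unique smooth solutions for a short time, as proved by Song and Sun \cite{SS} and by Song \cite{S}. Local solutions at low regularity were obtained by Huang and Tataru \cite{HT}, and global ones near a plane by Li \cite{Li} and by Huang, Li and Tataru \cite{HLT}.

Concerning singularities, Khesin and Yang \cite{KY} found that a product of two round spheres of different dimensions collapses in finite time. The first such example is $\mathbb S^1\times\mathbb S^2\subset\R^5$. In $\R^4$ the same ansatz gives the tori $\mathbb S^1\times\mathbb S^1$, whose radii are exponentials in time. To our knowledge it was not known whether a smooth closed surface in $\R^4$ can become singular in finite time. We shall prove that it can.

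\subsection{Reduction to one dimension using the Hopf fibration}
We identify $\R^4=\C^2$ and $\R^3=\C\times\R$, and we consider the map
\[
\pi(z_1,z_2)=\Big(\frac{z_1z_2}2,\frac{|z_1|^2-|z_2|^2}4\Big),\qquad |\pi(z)|=\frac{|z|^2}4 .
\]
Its fibres are the orbits of $(z_1,z_2)\mapsto(e^{i\theta}z_1,e^{-i\theta}z_2)$. The preimage of an embedded closed curve that avoids the origin is an embedded torus. We check in the Appendix that the tori $\pi^{-1}(\chi(t))$, suitably oriented, move by \eqref{SMCF} exactly when
\begin{equation}\label{WBF}
\chi_t=|\chi|\,\chi_x\wedge\chi_{xx},\qquad |\chi_x|=1 .
\end{equation}
The tangent vector then solves $T_t=(|\chi|\,T\wedge T_x)_x$. This reduction is an instance of the Gibbons--Hawking ansatz, which was used for the mean curvature flow by Lotay and Oliveira \cite{LO}.

Straight lines are stationary solutions of \eqref{WBF}. The vertical line through $(\eps,0)$ corresponds to the conic $z_1z_2=2\eps$, which has a neck of radius $2\sqrt{|\eps|}$. For $\eps=0$ it degenerates into two planes. Our aim is to make a smooth closed curve hit the origin.

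\subsection{Formation of a singularity from smooth data}
Let $\sigma$ be the reflection in the horizontal plane $\C\times\{0\}$. We fix any smooth embedded closed curve $\Gamma$, parametrized by arclength, such that
\[
\Gamma(-x)=\sigma\Gamma(x)\quad\text{for all }x,\qquad \Gamma(x)=xe_3\quad\text{for }|x|\le1 .
\]
We denote by $A$ the second fundamental form of a surface.

\begin{theorem}\label{th}
For every $t_0<0$ close enough to $0$ there is a smooth solution $\Sigma_t=\pi^{-1}(\chi(t))$, $t\in[t_0,0)$, of \eqref{SMCF}, made of embedded tori, that becomes singular at $t=0$. The curve $\chi(t_0)$ tends to $\Gamma$ in $C^1$ as $t_0\to0$. Moreover, the following holds as $t\to0^-$.

i) The distance $\rho(t)$ from $\Sigma_t$ to the origin satisfies
\begin{equation}\label{rate}
\rho(t)=\sqrt{|t|}\,\exp\left(-\sqrt{\tfrac12\log\tfrac1{|t|}}+O\Big(\big(\log\tfrac1{|t|}\big)^{\frac14}\Big)\right),
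\end{equation}
and $\max_{\Sigma_t}|A|$ is comparable to $1/\rho(t)$. The integral $\int_{\Sigma_t}|H|^2$ stays bounded.

ii) For some real function $\theta(t)$, the $C^2$ distance between $\rho(t)^{-1}\Sigma_t$ and the conic $z_1z_2=\frac12e^{i\theta(t)}$ tends to zero on bounded sets.

iii) The curves $\chi(t)$ converge in $C^1$ to an embedded curve through the origin. Its preimage is a $C^1$ immersed sphere with a single double point, where the tangent planes are $z_1=0$ and $z_2=0$.
\end{theorem}

The initial torus is $C^\infty$, and it can be taken real analytic, see Remark \ref{rem}. In contrast with the collapse of products of spheres, the singularity occurs at one point and it is not self-similar, since $\rho(t)\ll\sqrt{|t|}$.

\subsection{Link with fluid mechanics and with other concentration phenomena}
Equation \eqref{SMCF} is the localized induction approximation for vortex membranes of the Euler equations \cite{Sh,K}, and it also appears in the vortex limit of the Gross--Pitaevskii equation \cite{J}. Theorem \ref{th} shows that in four dimensions this approximation drives a smooth membrane to a change of topology.

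The mechanism is related to a computation in \cite{BV2}: a corner of a filament transfers linear momentum, at a rate proportional to the jump of the tangent vector. In \eqref{WBF} the inertia of the curve per unit length is $1/|\chi|$, so the inertia of the neck is only logarithmically large. At the scale $|t|$ our curve looks like a small corner, of complex angle $I(t)$, that pulls the neck with velocity $\eps'$. We shall show that
\[
I\approx\eps'\log\frac{|t|}{|\eps|},\qquad I'\approx-\frac{\eps'}{|t|},
\]
and these two laws lead to \eqref{rate}.

The general scheme of the proof, namely a higher order energy estimate, modulation laws and a topological choice of the data, is the one used for wave maps by Rapha\"el and Rodnianski \cite{RR} and for 2-D Schr\"odinger maps by Merle, Rapha\"el and Rodnianski \cite{MRR}. The leading term in \eqref{rate} is the one known for the Keller--Segel system \cite{HV,RS}. Neck pinches of the same shape occur in the Lagrangian mean curvature flow \cite{LO}, where a maximum principle is available. The main point here is that the worst terms in the energy estimate for the acceleration of the curve have a good sign while the neck is closing. As a consequence we shall not need an approximate solution.

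\section{Proof of Theorem \ref{th}}

\begin{proof}
We consider solutions of \eqref{WBF} of some length $2L$ such that $\chi(t,-x)=\sigma\chi(t,x)$ and $T(t,0)=e_3$. These properties are preserved by the flow. We write
\[
\chi(t,0)=(\eps(t),0),\qquad f=|\chi| .
\]
Let $N=n_1+in_2$ be the parallel normal frame along the curve with $N(t,0)=e_1+ie_2$, and let $\psi$ be the filament function:
\begin{equation}\label{frame}
T_x=\Re(\overline\psi N),\qquad N_x=-\psi T .
\end{equation}
We introduce
\[
\varphi=if\psi,\qquad h=\chi\cdot N,\qquad a=\frac{f_t}f,\qquad \gamma=\int_0^x\frac{\Re(\overline\varphi\varphi_x)}f\,dx',\qquad u=\varphi_t-i\gamma\varphi .
\]
All these functions are even and $2L$-periodic in $x$. So we work on $[0,L]$, which is the domain of integration unless otherwise stated, and $\varphi_x$ vanishes at both endpoints. The computations in the Appendix give
\begin{equation}\label{vel}
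\chi_t=\Re(\overline\varphi N),\qquad T_t=\Re(\overline{\varphi_x}N),\qquad a=\frac{\Re(\overline\varphi h)}{f^2},
\end{equation}
\begin{equation}\label{eqphi}
\Big(\frac\varphi f\Big)_t=i\varphi_{xx}+i\gamma\frac\varphi f,\qquad\text{that is}\qquad u=if\varphi_{xx}+a\varphi .
\end{equation}
In particular $\varphi_0(t):=\varphi(t,0)$ equals $\eps'(t)$. We also have $|h|\le f$, $h(t,0)=\eps$ and $|h_x|=|\psi\,\chi\cdot T|\le|\varphi|$.

We shall control the two energies
\[
W=\int\frac{|\varphi|^2}f\,dx,\qquad E=\int\frac{|u|^2}f\,dx
\]
in terms of the following quantities, defined for $t<0$:
\[
s=\log\frac1{|t|},\quad d=|\eps|,\quad b=|\varphi_0|,\quad\Lambda=\log\frac1b,\quad\nu=\frac b{|t|},\quad\mu=\frac{b^{3/4}}{|t|}.
\]
The angle of the corner is measured by
\[
I(t)=\int\zeta\,\frac\varphi f\,dx,\qquad\zeta(t,x)=e^{-x/\tau(t)},\qquad\tau(t)=|t|\Big(i+\frac1s\Big).
\]

Our bootstrap assumptions are
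\begin{gather}
|\eps-t\varphi_0|\le\tfrac1{10}|t|b,\label{B1}\\
\sqrt s\le\Lambda\le\tfrac65s,\label{B2}\\
W\le M,\qquad E\le M\nu^2,\label{B3}\\
\|T(t)-T(t_0)\|_{L^\infty}\le c_0 .\label{B4}
\end{gather}
The curve $\chi(t_0)$ will be $C^1$-close to $\Gamma$, and $\chi=(\eps,0)+\int_0^xT$. Hence we can fix $c_0$, depending only on $\Gamma$, so that these assumptions imply that $\chi(t)$ is embedded and that
\begin{equation}\label{fd}
f\simeq d+x\quad\text{on }[0,L],\qquad d\simeq|t|b .
\end{equation}
The letter $C_0$ denotes constants that depend only on $\Gamma$. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may also depend on $M$, except in \eqref{fd}. We first choose $M$, and then $t_0$ close to $0$. By \eqref{B2}, $b$ is then smaller than any given power of $1/s$ or $1/\Lambda$.

In Lemma \ref{apriori} below we prove that \eqref{B1}--\eqref{B4} imply
\begin{equation}\label{pw}
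|\varphi_x|+\frac{|\varphi|^2}f\lesssim\mu,
\end{equation}
\begin{equation}\label{en}
W'\lesssim\mu W,\qquad E'\le C_0\frac{\nu^2}{|t|},
\end{equation}
\begin{equation}\label{mod}
I=\Lambda\varphi_0\big(1+O(\Lambda^{-\frac12})\big),\qquad I'=-\frac{\varphi_0}{|t|}\big(1+O(\Lambda^{-\frac12})\big).
\end{equation}

\medskip
We now define a family of initial data, indexed by $\alpha\in\C$ with $|\alpha|\le\frac1{20}$. Let $b_0=|t_0|$ and $s_0=\log(1/b_0)$. On $|x|\le1$ we solve $\chi_x=T$ and \eqref{frame} with
\[
\psi=-\frac{ib_0}{|\chi|},\qquad\chi(0)=\big(t_0b_0(1+\alpha),0\big),\qquad T(0)=e_3,\qquad N(0)=e_1+ie_2 .
\]
As long as $|T-e_3|\le\frac12$ we have $|\chi|\simeq b_0^2+|x|$, and therefore $|T-e_3|\le C_0b_0s_0$. So the solution exists on $[-1,1]$. It is symmetric, and on $\frac12\le|x|\le1$ it is within $C_kb_0s_0$ of $xe_3$ in $C^k$, for every $k$. We glue it to $\Gamma$ with an even cutoff, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$, and we reparametrize by arclength.

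This gives smooth curves $\chi(t_0)$ that depend continuously on $\alpha$ and tend to $\Gamma$ in $C^1$ as $t_0\to0$. On $[0,\frac12]$ we have $\varphi=b_0$, so $|u|=|a\varphi|\le b_0^2/f$ there. On the rest of the curve $\varphi$ and $u$ are bounded. Since $\nu(t_0)=1$, we get
\begin{equation}\label{init}
W(t_0)\le C_0,\qquad E(t_0)\le C_0\Big(1+\int\frac{b_0^4}{f^3}\,dx\Big)\le C_0\nu(t_0)^2 .
\end{equation}
Thus, for $M$ large, \eqref{B1}--\eqref{B4} hold at $t_0$ with strict inequalities.

\medskip
Next we show that \eqref{B2}--\eqref{B4} improve on any interval $[t_0,t_1)$ on which \eqref{B1}--\eqref{B4} hold. Let
\[
\lambda=\log\frac1{|I|},\qquad p=\frac I\lambda .
\]
From \eqref{mod} and $ds=dt/|t|$ we obtain
\begin{equation}\label{lam}
\lambda=\Lambda-\log\Lambda+O(\Lambda^{-\frac12}),\qquad\frac{d\lambda}{ds}=\frac1\lambda\big(1+O(\lambda^{-\frac12})\big),
\end{equation}
\begin{equation}\label{p}
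p=\varphi_0\big(1+O(\Lambda^{-\frac12})\big),\qquad\Big|\frac{p'}p\Big|\lesssim\frac1{\Lambda|t|}.
\end{equation}
At time $t_0$ we have $s_0/2\le\lambda\le s_0$. Since $d(\lambda^2)/ds\ge\frac32$ and $d\lambda/ds\le1$, it follows that $\frac32s\le\lambda^2\le s^2$. Hence $\frac65\sqrt s\le\Lambda\le s+2\log s$, which improves \eqref{B2}.

From \eqref{B2} we also have
\begin{equation}\label{intmu}
\int_{t_0}^{t_1}\mu\,dt=\int b^{\frac34}\,ds\le\int_{s_0}^\infty e^{-\frac34\sqrt s}\,ds,
\end{equation}
and the right-hand side tends to zero with $t_0$. By \eqref{vel} and \eqref{pw} we have $|T_t|\lesssim\mu$, so \eqref{B4} improves. By \eqref{en} we get $W\le2W(t_0)\le C_0$. Finally, \eqref{p} gives
\[
\frac d{dt}\frac{|p|^2}{t^2}=\big(2+O(\Lambda^{-1})\big)\frac{|p|^2}{|t|^3}\ge\frac{\nu^2}{|t|}.
\]
Integrating the second inequality in \eqref{en} and using \eqref{init}, we find $E\le C_0|p|^2/t^2\le C_0\nu^2$. Therefore \eqref{B3} improves if $M$ is large in terms of $\Gamma$.

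\medskip
It remains to keep \eqref{B1}, and for this we have to choose $\alpha$. Let
\[
Z=\frac\eps{tp}-1 .
\]
From $\eps'=\varphi_0$ and \eqref{p} we get
\begin{equation}\label{Z}
Z'=\frac1t\Big(\frac{\varphi_0}p-1-Z\Big)-(1+Z)\frac{p'}p=\frac{Z+O(\Lambda^{-\frac12})}{|t|},\qquad Z(t_0)=\alpha+O(s_0^{-\frac12}).
\end{equation}
Let $t_*(\alpha)\le0$ be the supremum of the times up to which the solution is smooth, \eqref{B1}--\eqref{B4} hold and $|Z|<\frac1{40}$. We set $t_*(\alpha)=t_0$ if $|Z(t_0)|\ge\frac1{40}$. Note that $|Z|\le\frac1{40}$ and \eqref{p} improve \eqref{B1}.

Suppose that $t_*(\alpha)<0$ for every $\alpha$. Up to time $t_*(\alpha)$, both $1/f$ and $\|\varphi\|_{H^2}$ are bounded, by \eqref{B2}, \eqref{B3}, \eqref{fd}, \eqref{pw} and \eqref{eqphi}. By Lemma \ref{local} in the Appendix, the solution extends smoothly past $t_*(\alpha)$ and depends continuously on $\alpha$. All four bootstrap inequalities are strict on $[t_0,t_*(\alpha)]$, so $|Z(t_*(\alpha))|\ge\frac1{40}$.

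By \eqref{Z}, $|Z|$ has a positive derivative wherever $|Z|\ge\frac1{50}$. Hence $t_*$ is continuous, and $\alpha\mapsto Z(t_*(\alpha))$ is a continuous function on the closed disc that does not vanish. On the circle $|\alpha|=\frac1{20}$ we have $t_*=t_0$, so this function equals $\alpha+O(s_0^{-1/2})$ and winds once around zero. This is a contradiction. Thus for some $\alpha$ the solution is smooth and satisfies \eqref{B1}--\eqref{B4} on all of $[t_0,0)$. In particular the tori $\Sigma_t$ are embedded.

\medskip
We now read off the statements of the theorem. Integrating \eqref{lam} gives $\Lambda=\sqrt{2s}+O(s^{1/4})$ as $t\to0$. For $|x|\le|t|$, \eqref{pw} gives $|\varphi|\lesssim b^{3/4}$, so that $|T-e_3|\lesssim b^{3/4}\Lambda$. Together with \eqref{fd} this shows that $\min f=d(1+o(1))$. Therefore
\[
\rho(t)=2\sqrt d\,(1+o(1))\simeq\sqrt{|t|}\,e^{-\Lambda/2},
\]
which is \eqref{rate}.

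The rescaled curve $\xi\mapsto d^{-1}\chi(t,d\xi)$ passes through $(\eps/d,0)$ with tangent $e_3$. Its curvature $d|\varphi|/f$ tends to zero on bounded sets. Since $\pi$ is homogeneous of degree two, this proves ii). It also gives $\max|A|\gtrsim1/\rho$, because the conic is not flat. The opposite bound follows from \eqref{AH} and \eqref{pw}, as $\mu\ll1/d$. By \eqref{AH} again, $\int_{\Sigma_t}|H|^2=8\pi W$ is bounded. This proves i).

By \eqref{intmu}, $T(t)$ converges uniformly as $t\to0$, and $\eps(t)\to0$. The limit curve $(w(x),y(x))$ is embedded by \eqref{B4}, and it passes through the origin with tangent $e_3$. Over small $x>0$ its preimage is given by $|z_1|^2=2(f+y)$ and $z_2=2w/z_1$. Here $2(f+y)$ is a $C^1$ function of $x$ with derivative $4$ at $0^+$. So the preimage is a graph over the $z_1$-plane, with gradient bounded by $C(|w'|+|w|/x)$, which tends to zero at the origin. The part $x<0$ is obtained by exchanging $z_1$ and $z_2$. The preimage is thus an annulus closed by two $C^1$ discs that meet at the origin, and iii) follows.

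Only the estimates \eqref{pw}--\eqref{mod} are left to prove.
\end{proof}

\begin{lemma}\label{apriori}
Let $\chi$ be a smooth symmetric solution of \eqref{WBF} that satisfies \eqref{B1}--\eqref{B3} and \eqref{fd} at some time $t<0$. If $|t|$ is small enough in terms of $M$, the following holds at that time.

i) We have \eqref{pw}, as well as
\begin{equation}\label{hphi}
|\varphi|\,|h-\eps|+d\,|\varphi-\varphi_0|\lesssim\mu f^2,
\end{equation}
\begin{equation}\label{TV}
\int|\zeta|\,|\varphi_{xx}|\,dx\lesssim\nu\Lambda^{\frac12}.
\end{equation}

ii) The energies satisfy \eqref{en}, with $C_0$ independent of $M$.

iii) The function $I$ satisfies \eqref{mod}.
\end{lemma}

\begin{proof}
We start with i). By \eqref{eqphi} and $|a|\le|\varphi|/f$ we have
\begin{equation}\label{ell}
|\varphi_{xx}|\le\frac{|u|}f+\frac{|\varphi|^2}{f^2}.
\end{equation}
We split $[0,L]$ at the point $1/\mu=|t|b^{-3/4}$. It is much larger than $d$, and it is at most $|t|^{1/10}$ by \eqref{B2}.

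For $x\le1/\mu$ let $m(x)=\int_0^x|\varphi_{xx}|$. As $\varphi_x(0)=0$, we have $|\varphi_x|\le m$ and $|\varphi-\varphi_0|\le xm$. Since $\int_0^{1/\mu}dx/f\lesssim\Lambda$ and $b^2/d\simeq\nu$, \eqref{ell} gives
\[
m(x)\lesssim(E\Lambda)^{\frac12}+\frac{b^2}d+\frac{m(x)^2}\mu\lesssim\nu\Lambda^{\frac12}+\frac{m(x)^2}\mu .
\]
The ratio $\nu\Lambda^{1/2}/\mu=b^{1/4}\Lambda^{1/2}$ is small. By continuity in $x$ we get
\begin{equation}\label{inner}
m(x)\lesssim\nu\Lambda^{\frac12}\le\mu,\qquad|\varphi|\lesssim b+x\nu\Lambda^{\frac12}\qquad\text{for }x\le1/\mu .
\end{equation}
In this region it follows that $|\varphi|^2/f\lesssim b^2/d+x\nu^2\Lambda\lesssim\mu$. Using $|h_x|\le|\varphi|$ we also get
\[
|\varphi|\,|h-\eps|\lesssim x\,(b^2+x^2\nu^2\Lambda)\lesssim\mu f^2 .
\]

For $1/\mu\le r\le L$ let $\Phi(\xi)=\varphi(r\xi)$, $\xi\in[\frac12,1]$. On the corresponding interval $f\simeq r$, so $\|\Phi\|_{L^2}\lesssim1$ by \eqref{B3}. Then \eqref{ell} gives
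\[
\|\Phi''\|_{L^2}\lesssim rE^{\frac12}+\|\Phi\|_{L^\infty}\|\Phi\|_{L^2}\lesssim r\nu+\|\Phi\|_{L^\infty}.
\]
The Gagliardo--Nirenberg inequality yields $\|\Phi\|_{L^\infty}\lesssim\|\Phi\|_{H^2}^{1/4}$. Hence $\|\Phi\|_{H^2}\lesssim1+r\nu$ and $\|\Phi\|_{L^\infty}\lesssim(1+r\nu)^{1/4}$. On $[r/2,r]$ we therefore have
\begin{equation}\label{outer}
\frac{|\varphi|}f+\frac{|\varphi|^2}f+|\varphi_x|+\int_{r/2}^r|\varphi_{xx}|\lesssim\frac{1+r\nu}r\lesssim\mu .
\end{equation}
This completes the proof of \eqref{pw}. In this region $|h-\eps|\lesssim f$, so \eqref{outer} bounds the first term in \eqref{hphi}. The second term is bounded everywhere by $Cd\mu x\lesssim\mu f^2$.

Finally, we have
\begin{equation}\label{zeta}
|\zeta|\le e^{-x/(2s|t|)} .
\end{equation}
For $x\ge1/\mu$ the exponent is at most $-b^{-1/2}$. Summing \eqref{outer} over dyadic values of $r$, we see that this region contributes $O(\nu)$ to \eqref{TV}. The region $x\le1/\mu$ is covered by \eqref{inner}.

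\medskip
We turn to ii). In the Appendix we derive the identities
\begin{equation}\label{idW}
W'=\int a\,\frac{|\varphi|^2}f\,dx,
\end{equation}
\begin{equation}\label{idE}
E'=\int\frac{3\Re(\overline\varphi h)|u|^2+2\Re(\overline uh)\Re(\overline u\varphi)}{f^3}\,dx+2\int\frac{\Re(\overline uG)}f\,dx,
\end{equation}
where
\begin{equation}\label{G}
G=\Big(\frac{|\varphi|^2}{f^2}-3a^2-|\varphi_x|^2-\frac{\Im(\overline\varphi u)}f\Big)\varphi-2\Re(\overline\varphi\varphi_x)\varphi_x .
\end{equation}
By \eqref{B1} we can write $\eps=t\varphi_0(1+\eta)$ with $|\eta|\le\frac1{10}$. As $t<0$, we have $\Re(\overline{\varphi_0}\eps)<0$. Then \eqref{hphi} gives $a\le C\mu$, and so $W'\lesssim\mu W$.

In the first integral of \eqref{idE} we replace $(\varphi,h)$ by $(\varphi_0,\eps)$. By \eqref{hphi} the error is $O(\mu E)$. The numerator becomes
\begin{multline*}
t\Big(3b^2(1+\Re\eta)|u|^2+2\big(\Re(\overline u\varphi_0)\big)^2+2\Re(\overline u\varphi_0\eta)\Re(\overline u\varphi_0)\Big)\\
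\le-|t|b^2(3-5|\eta|)|u|^2\le-2|t|b^2|u|^2 .
\end{multline*}
For the second integral we use that $|\varphi|^3\le8b^3+4|\varphi-\varphi_0|^2|\varphi|$. Together with \eqref{pw} this gives
\[
|G|\le C_0\frac{b^3}{f^2}+C\mu^2|\varphi|+C\mu|u| .
\]
Therefore
\[
E'\le\int\frac{-2|t|b^2|u|^2+C_0b^3|u|}{f^3}\,dx+C\mu E+C\mu^2(WE)^{\frac12}.
\]
Maximizing the numerator in $|u|$, we bound the integral by
\[
C_0\frac{b^4}{|t|}\int\frac{dx}{f^3}\le C_0\frac{b^4}{|t|d^2}\le C_0\frac{\nu^2}{|t|}.
\]
By \eqref{B3} the last two terms are $O(b^{1/2}\nu^2/|t|)$. This proves ii).

\medskip
To prove iii) we set
\[
f_0=\sqrt{d^2+x^2},\qquad\omega=b^{\frac34}\Big(1+\frac x{|t|}\Big).
\]
By \eqref{pw} we have $|\varphi|\lesssim b+\mu x$, so that $\int_0^x|\varphi|/f\lesssim b\log(2+x/d)+\mu x\lesssim\omega$. Hence, on all of $[0,L]$,
\begin{equation}\label{om}
|\varphi|+|T-e_3|\lesssim\omega,\qquad|f-f_0|\lesssim x\omega,\qquad|\gamma|\lesssim\mu\omega .
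\end{equation}
From \eqref{zeta} and $\Lambda\lesssim s$ we get
\begin{equation}\label{mom}
\int|\zeta|\,\omega^k\Big(\frac1f+\frac1{|t|}\Big)dx\lesssim b^{\frac{3k}4}s^{k+1},\qquad k=1,2 .
\end{equation}
Moreover $\zeta(t,L)$ is smaller than any power of $|t|$, while $b\ge|t|^{6/5}$. So the boundary terms at $x=L$ are absorbed by the errors below, and we omit them.

By \eqref{om} and \eqref{mom},
\[
I=\varphi_0\int\frac\zeta{f_0}\,dx+\int\zeta\,\frac{\varphi-\varphi_0}{f_0}\,dx+O(b^{\frac32}s^3).
\]
The first integral is $\log(|t|/d)+O(1)=\Lambda+O(1)$. Indeed $\zeta=1+O(x/|t|)$ for $x\le|t|$, and for $x\ge|t|$ we integrate by parts. In the second integral we replace $f_0$ by $x$, with an error $O(\mu d)$. The function $g=(\varphi-\varphi_0)/x$ vanishes at $0$, and $g_x=x^{-2}\int_0^xx'\varphi_{xx}\,dx'$. Since $|\zeta|$ decreases in $x$, an integration by parts, Fubini's theorem and \eqref{TV} give
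\[
\Big|\int\zeta g\,dx\Big|\lesssim|\tau|\int|\zeta||g_x|\,dx\le|\tau|\int|\zeta||\varphi_{xx}|\,dx\lesssim b\Lambda^{\frac12}.
\]
This proves the first formula in \eqref{mod}.

For the second one we use \eqref{eqphi} and integrate by parts twice:
\[
I'=-\frac{i\varphi_0}\tau+\frac{\tau'+i}{\tau^2}\int\zeta\varphi\,dx+\frac{\tau'}{\tau^2}\int\zeta\varphi\Big(\frac xf-1\Big)dx+i\int\gamma\zeta\,\frac\varphi f\,dx .
\]
The first term equals $-\varphi_0|t|^{-1}(1+O(1/s))$. For the second term we note that $\tau'+i=O(1/s)$ and that
\[
\frac1{\tau^2}\int\zeta\varphi\,dx=\frac{\varphi_0}\tau+\int\zeta\varphi_{xx}\,dx=O(\nu\Lambda^{\frac12}).
\]
As $\Lambda\lesssim s$, the second term is $O(\nu\Lambda^{-1/2})$. By \eqref{om} we have $|x/f-1|\lesssim\omega+d/f$. Then \eqref{mom} shows that the last two terms are $O(\nu b^{1/2}s^3)$, which is also $O(\nu\Lambda^{-1/2})$. This ends the proof.
\end{proof}

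\section{Appendix: computations on the reduced flow}

We first derive \eqref{WBF}. On the orthogonal complement of the orbit through $z\ne0$, the differential $d\pi$ is a similarity of ratio $|z|/2=|\pi(z)|^{1/2}$. This is immediate at $z=(r,0)$, and the general case follows by symmetry. The orbit has length $2\pi|z|$. So on the torus lying over a curve $\chi$, the area element integrated along the orbits is $4\pi\,dx$.

The vector $H$ is invariant under the action and orthogonal to the orbits. For an invariant normal field $V$, the first variations of area and of length give
\[
4\pi\int\frac{d\pi(H)\cdot d\pi(V)}{|\chi|}\,dx=4\pi\int T_x\cdot d\pi(V)\,dx,
\]
where the integrals are over the whole curve. Hence $d\pi(H)=|\chi|\,T_x$. The map $d\pi$ sends the normal plane of the torus conformally onto that of the curve. We orient the torus so that $J$ corresponds to $T\wedge\cdot\,$. Then invariant solutions of \eqref{SMCF} project to solutions of \eqref{WBF}, and the arclength parameter is preserved because $\chi_t$ is orthogonal to $\chi_x$ and $\chi_{xx}$. Conversely, a solution of \eqref{WBF} lifts to a solution of \eqref{SMCF} by lifting each trajectory $t\mapsto\chi(t,x)$ orthogonally to the orbits. We also have
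\begin{equation}\label{AH}
|H|^2=\frac{|\varphi|^2}f,\qquad|A|\le C\,\frac{1+|\varphi|}{\sqrt f}.
\end{equation}
For the second bound we reduce by scaling to $f=1$, and note that $A$ is a smooth function of $(\chi,T,T_x)$ that is affine in $T_x$.

\medskip
Next we compute the evolution of the frame. The symmetry of the curve gives $N(t,-x)=\sigma N(t,x)$. Since $T(t,L)$ is vertical, $N$ is periodic, and $\psi$ is even and periodic. The operator $T\wedge\cdot$ multiplies the complex coordinate of a normal vector by $i$, so $\chi_t=\Re(\overline\varphi N)$. Differentiating in $x$ and using $\Re(\overline\varphi\psi)=0$ we get $T_t=\Re(\overline{\varphi_x}N)$. This proves \eqref{vel}.

It follows that $N_t=-\varphi_xT+i\gamma N$ for some real function $\gamma$ with $\gamma(t,0)=0$. The relation $N_{xt}=N_{tx}$ reads
\[
\psi_t=\varphi_{xx}+i\gamma\psi,\qquad\gamma_x=\Im(\overline\psi\varphi_x)=\frac{\Re(\overline\varphi\varphi_x)}f .
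\]
So $\gamma$ is the function defined in Section 2, and \eqref{eqphi} holds. Since $\partial_t|\varphi|^2=2\Re(\overline\varphi u)$ and $\int\Re(i\overline\varphi\varphi_{xx})\,dx=0$, we obtain \eqref{idW}.

Let $D=\partial_t-i\gamma$, so that $u=D\varphi$. We have
\[
D\varphi_{xx}=u_{xx}+2i\gamma_x\varphi_x+i\gamma_{xx}\varphi,\qquad Dh=\varphi-(\chi\cdot T)\varphi_x .
\]
Applying $D$ to $u=if\varphi_{xx}+a\varphi$ we find
\[
Du=ifu_{xx}+2au+(a_t-a^2)\varphi-2f\gamma_x\varphi_x-f\gamma_{xx}\varphi .
\]
From \eqref{vel}, \eqref{eqphi} and $f_x=\chi\cdot T/f$ we get
\begin{align*}
a_t&=\frac{\Re(\overline uh)+|\varphi|^2-(\chi\cdot T)\Re(\overline\varphi\varphi_x)}{f^2}-2a^2,\\
f\gamma_{xx}&=|\varphi_x|^2+\frac{\Im(\overline\varphi u)}f-\frac{(\chi\cdot T)\Re(\overline\varphi\varphi_x)}{f^2}.
\end{align*}
The terms containing $\chi\cdot T$ cancel, and we are left with
\[
Du=ifu_{xx}+2au+\frac{\Re(\overline uh)}{f^2}\,\varphi+G,
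\]
with $G$ as in \eqref{G}. Since $E'=\int\big(2\Re(\overline uDu)-a|u|^2\big)f^{-1}dx$, the identity \eqref{idE} follows.

\medskip
Finally we give the local theory used in Section 2. It relies on the following result of \cite{SS,S}: for every smooth immersion of a closed oriented surface in $\R^4$, equation \eqref{SMCF} has a unique smooth solution for a short time.

\begin{lemma}\label{local}
Every smooth closed immersed curve in $\R^3\setminus\{0\}$, with $\chi(-x)=\sigma\chi(x)$ and $T(0)=e_3$, generates a unique maximal smooth solution of \eqref{WBF}, which keeps these properties. The solution can be continued as long as $\|1/f\|_{L^\infty}+\|\varphi\|_{H^2}$ stays bounded. On compact subintervals of its lifespan it depends continuously on the initial curve in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
We solve \eqref{SMCF} for the torus lying over the curve. By uniqueness the solution is equivariant under the circle action. It avoids the origin, since an immersion cannot map an orbit to a point. So it projects to a solution of \eqref{WBF}, which is unique because solutions lift. The equation is invariant under $\chi(t,x)\mapsto\sigma\chi(t,-x)$, so the symmetry is preserved. Then $T(t,0)$ is vertical, and it equals $e_3$ by continuity.

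Suppose that $1/f$ and $\|\varphi\|_{H^2}$ are bounded on a bounded time interval. Then $f$ and $f_t$ are bounded too, as $|\chi_t|=|\varphi|$. Let $k\ge3$, and assume by induction that $\|\varphi\|_{H^{k-1}}$ is bounded. Differentiating $\varphi_t=if\varphi_{xx}+(a+i\gamma)\varphi$, we see that $v=\partial_x^k\varphi$ solves
\[
v_t=if^{1-k}(f^kv_x)_x+R,\qquad R=i\sum_{j=2}^k\binom kj\,\partial_x^jf\,\partial_x^{k+2-j}\varphi+\partial_x^k\big((a+i\gamma)\varphi\big).
\]
By \eqref{frame}, $\partial_x^jf$ involves at most $j-2$ derivatives of $\varphi$, and $\partial_x^jh$ at most $j-1$. Also $\partial_x^ja$ and $\partial_x^j\gamma$ involve at most $j$ of them. Hence $\|R\|_{L^2}\le C(1+\|v\|_{L^2})$. Gronwall's lemma applied to $\int f^{k-1}|v|^2dx$ bounds $\|\varphi\|_{H^k}$. So all derivatives stay bounded, and the solution can be continued.

Let now $\chi$ be smooth on $[t_0,t_1]$, and consider data $\chi^n(t_0)$ converging to $\chi(t_0)$. We stop $\chi^n$ at time $t_1$, or earlier if $\|1/f\|_{L^\infty}+\|\varphi\|_{H^2}$ exceeds by $1$ its maximum for $\chi$. Up to that time all derivatives are bounded uniformly in $n$. By compactness and uniqueness, $\chi^n-\chi$ tends to zero with all its derivatives, after rescaling $x$ to a common period. So for large $n$ the stopping time is $t_1$.
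\end{proof}

\begin{remark}\label{rem}
The conditions imposed on the family of initial data are open in the $C^5$ topology of symmetric curves. So every continuous family close to ours also contains a curve for which statements i)--iii) of Theorem \ref{th} hold. Truncating the Fourier series of the initial curves, we obtain real analytic initial tori.

Our proof uses both the circle action and the reflection. We do not know whether the neck pinch persists for data without these symmetries. Another natural question is whether the flow can be continued uniquely after $t=0$, as it can for the filaments with a corner in \cite{BV1}.
\end{remark}

\end{document}
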